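\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nx}{\operatorname{next}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\val}{\operatorname{val}}
\renewcommand{\bar}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\title[Undecidability of billiards and interval exchanges]{On undecidability of polygonal billiards and interval exchanges over number fields}
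\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a planar polygonal billiard table and a trajectory on it such that no algorithm decides whether the trajectory passes through a given algebraic point.
The table is a rectangle with finitely many triangular obstacles, and all its angles are multiples of $\pi/4$.
Such a table exists with vertices over a real number field $K$ if and only if $K$ has degree at least three.
The same condition on $K$ is necessary and sufficient for the undecidability of minimality of interval exchanges over $K$.
Thus Boshernitzan's algorithm for quadratic fields extends to no field of higher degree, whatever its signature.
The proof is based on an explicit non-periodic renormalization whose lengths are controlled by a Pisot unit.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Recall that an {\it interval exchange} cuts an interval into finitely many pieces and rearranges them by translations.
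Such maps appear as return maps of billiards in polygons whose angles are rational multiples of $\pi$.
If all the data are algebraic numbers, then any finite part of an orbit can be computed exactly.
We study whether questions about the whole orbit can be decided.

\vspace{2mm}

In 1990 C.~Moore~\cite{Moore} showed that the motion of one particle in space can simulate a Turing machine.
J.~Reif, J.~Tygar, and A.~Yoshida~\cite{RTY} proved in 1994 that ray tracing is undecidable for several kinds of three-dimensional optical systems; their work left the planar case open.
E.~Miranda and I.~Ramos~\cite{MR} recently simulated Turing machines by planar billiards with curved walls.
For piecewise affine maps of the plane, reachability is undecidable by~\cite{KCG}; for the one-dimensional problem see~\cite{GKO}.
The usual simulations shift the digits of a coordinate by stretching it.
Flat mirrors and interval exchanges stretch nothing.

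\vspace{2mm}

Over quadratic fields interval exchanges are well understood.
In 1988 M.~Boshernitzan~\cite{Bosh} found an algorithm that tests them for minimality and aperiodicity.
With C.~Carroll he extended to them Lagrange's theorem on periodic continued fractions (see~\cite{BC} and also~\cite{DP}).
In higher degree there are detailed results on self-similar examples, such as the cubic map of Arnoux and Yoccoz (see~\cite{LV,PLV}),
and criteria of minimality in terms of connections between the discontinuities (see~\cite{FH}).
These results give no general decision procedure, and we show that there is none
(Theorems~\ref{thm-orbit}, \ref{thm-min}, and~\ref{thm-bill}).

\vspace{2mm}

{\noindent
{\bf Main result.}
{\it
For a real number field $K$ the following are equivalent:
\begin{itemize}
\item $[K:\Q]\ge 3$;
\item minimality of interval exchanges over $K$ is undecidable;
\item on some polygonal table over $K$ with angles in $\frac{\pi}{4}\Z$ there is a vertical trajectory whose set of $K$-points is undecidable.
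\end{itemize}
}}

\vspace{2mm}

The proof has two main parts.

\vspace{1mm}

{\noindent
{\it $($i$)$ A renormalization with growing loops} (Proposition~\ref{prop-scheme}).}
We construct interval exchanges over $K$ whose induction consists of cycles.
Each cycle is a fixed word followed by a repeated word, and the number of repetitions grows by one from cycle to cycle.
The combinatorial data come from solving a linear system separately at every real and complex embedding of $K$.
This works when a unit is much larger than the inverses of its other conjugates, which is possible exactly in degree at least three.

\vspace{1mm}

{\noindent
{\it $($ii$)$ A point that carries a queue} (Section~\ref{sec-sim}).}
In the $n$-th cycle a point spells a word of length about $n$.
The lengths in this cycle are multiples of a difference of two units.
Because of this, a point whose consecutive words are almost shifts of each other has a telescoping expansion, and so lies in $K$.
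These words are the contents of a queue.

\vspace{2mm}

Several tools are classical.
The induction is a version of Rauzy induction~\cite{Rauzy} for the Dehn twists of the constructions of Thurston and Penner~\cite{Penner}.
Small conjugates were used to produce non-negative integer matrices by D.~Lind~\cite{Lind} and, for symmetric matrices, by J.~Pankau~\cite{Pankau}.
We assemble graphs from solutions of matching equations, in the spirit of F.~Leighton~\cite{Leighton},
and we use the two-point extensions of W.~Veech~\cite{Veech}.
Rauzy induction with a marked point also appears in a recent undecidability proof for parametric timed automata~\cite{PTA}.
There the question is whether suitable values of the parameters exist, while here the map is fixed.

\vspace{2mm}

{\noindent
{\bf Plan of the paper.}}
Section~\ref{sec-def} contains the definitions and the statements.
Section~\ref{sec-twist} describes the induction.
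Section~\ref{sec-real} gives a general construction of graphs, and Section~\ref{sec-scheme} applies it to obtain the renormalization.
The theorems are proved in Sections~\ref{sec-sim} and~\ref{sec-proofs}.
Section~\ref{sec-open} lists open problems.

\section{Definitions and theorems on undecidability}\label{sec-def}

Throughout, $K\subset\R$ is a number field and $\OO$ is its ring of integers.
Elements of $K$ are given to algorithms by their coordinates in a fixed basis over $\Q$.

\subsection{Interval exchanges}

\begin{definition}
An {\it interval exchange over $K$} is a bijection $T$ of $[0,1)$ together with a partition of $[0,1)$ into finitely many intervals $[a,b)$ with $a,b\in K$, on each of which $T$ is a translation.
It is {\it minimal} if all its orbits are dense.
A point is {\it regular} if its two-sided orbit contains no endpoint of these intervals.
\end{definition}

We also allow the domain to be a finite disjoint union of intervals, which we lay end to end and rescale.

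\begin{theorem}\label{thm-orbit}
Let $[K:\Q]\ge3$.
Then there exist a minimal interval exchange $T$ over $K$ and a regular point $p\in K$ such that the subset $\{T^np: n\in\Z\}$ of $K$ is undecidable.
\end{theorem}

\begin{theorem}\label{thm-min}
An algorithm deciding whether a given interval exchange over $K$ is minimal exists if and only if $[K:\Q]\le2$.
\end{theorem}

\subsection{Polygonal billiards}

\begin{definition}
A {\it table over $K$} is a bounded polygonal domain, not necessarily simply connected, whose vertices are in $K^2$
and whose sides form angles in $\frac\pi4\Z$ with the horizontal.
A {\it vertical trajectory} is a forward billiard trajectory that starts vertically at a point of $K^2$ and meets no vertex in the future or in the past.
\end{definition}

\begin{theorem}\label{thm-bill}
A table over $K$ with a vertical trajectory whose set of points in $K^2$ is undecidable exists if and only if $[K:\Q]\ge3$.
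The table can be taken to be a rectangle with finitely many disjoint right isosceles triangles removed.
\end{theorem}

For instance, one can take $K=\Q(\sqrt[3]2)$.

\subsection{Two known results}

We use the following facts.

\vspace{1mm}

{\noindent
{\it Decomposition} (see~\cite[Section~14.5]{KH} and~\cite{Bosh}).}
The domain of an interval exchange splits into finitely many invariant sets, each a finite union of intervals $[a,b)$, on each of which the map is either periodic or minimal.

\vspace{1mm}

{\noindent
{\it Boshernitzan's algorithm}~\cite{Bosh}.}
Minimality is decidable for interval exchanges over a field of degree at most two.

\begin{remark}\label{rem-comp}
No boundary point of a minimal component is regular.
Otherwise its orbit would consist of boundary points, so it would be finite, and all nearby points would be periodic.
Hence the boundary points lie in $K$.
The restriction to the component is therefore a minimal interval exchange over $K$, and regular points remain regular for it.
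\end{remark}

\section{Twists and itineraries}\label{sec-twist}

\subsection{The interval exchange of a weighted graph}

Let $G$ be a finite graph without loops or isolated vertices; multiple edges are allowed.
Fix a cyclic order of the half-edges at each vertex, and give each vertex $v$ a {\it weight} $x_v>0$.
For a half-edge $h$ let $h^+$ be the next half-edge at the same vertex, and let $\bar h$ be the other half of its edge.
If $\bar h$ is at the vertex $w$, we say that $h$ {\it points to} $w$ and has {\it length} $|h|=x_w$.
Set
$$
X=\{(h,\theta): 0\le\theta<|h|+|\bar h|\},\qquad J(h,\theta)=(\bar h,\theta).
$$
The {\it slide} $S(h,\theta)=(h^+,\theta-|h|)$ maps $\{\theta\ge|h|\}$ bijectively onto $\{\theta<|\bar h|\}$.
So the formula
$$
T=S\ \hbox{ on }\{\theta\ge|h|\},\qquad T=JS^{-1}J\ \hbox{ on }\{\theta<|h|\}
$$
defines an interval exchange of $X$, and $JTJ=T^{-1}$.

Let $\ell_v$ be the total length of the half-edges at $v$.
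If $x_v>\ell_v$, the {\it twist} at $v$ replaces $x_v$ with $x_v-\ell_v$.
It produces a subset $X'\subset X$ and an interval exchange $T'$ of $X'$.

\begin{lemma}\label{lem-twist}
The map $T'$ is the first return map of $T$ to $X'$.
\end{lemma}

\begin{proof}
The slide along $h$ changes only if $h$ points to $v$.
So $T'p=Tp$ except in two cases, which are exchanged by $J$ and inversion.
In one of them $T'p=(h,x_v-\ell_v+\theta)$, where $h$ is at $v$ and $0\le\theta<|h|$.
Then $Tp=(h,x_v+\theta)$, and the following iterates slide once around $v$ and arrive at $T'p$.
Each intermediate point $(g,\theta')$ has $\theta'\ge x_v-\ell_v+|g|$, so it is not in $X'$.
\end{proof}

\subsection{Itineraries}

Fix an infinite sequence of {\it steps}, each consisting of one or two twists at one vertex.

\begin{definition}
An {\it itinerary} is a walk $v_0,v_1,\ldots$ in $G$ together with times $\tau_0<\tau_1<\ldots$ such that:
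\begin{itemize}
\item the walk enters $v_k$ by a half-edge $g_k$ and leaves it by $h_k\ne g_k$, where $g_{k+1}=\bar h_k$;
\item step $\tau_k$ twists $v_k$, and no step strictly between $\tau_k$ and $\tau_{k+1}$ twists $v_k$ or $v_{k+1}$.
\end{itemize}
The $k$-th {\it arc} consists of the half-edges $g_k,g_k^+,\ldots$ up to, but not including, $h_k$.
Its total length at time $\tau_k$ is the {\it cost} $\gamma_k$.
The {\it point of the itinerary} is $(g_0,\sum_k\gamma_k)$.
\end{definition}

\begin{lemma}\label{lem-itin}
The point of an itinerary is a regular point of $X$ with an infinite orbit.
The points of two itineraries with the same times lie on one orbit if and only if their half-edges $g_k$ coincide for all large $k$.
Deleting an even number of initial terms of an itinerary does not change the orbit.
\end{lemma}

\begin{proof}
Put $\theta_k=\sum_{j\ge k}\gamma_j$, and let $\xi_k$ be the weight of $v_k$ just before step $\tau_k$.
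At that time $|h_k|=\xi_{k+1}$, so $\gamma_k+\xi_{k+1}\le\ell_{v_k}<\xi_k$.
Hence $\theta_k\le\xi_k$, and $(g_k,\theta_k)$ is in the domain at that time.

Let $X_k$ be the domain just after step $\tau_k$.
Slides along the $k$-th arc take $(g_k,\theta_k)$ to $(h_k,\theta_{k+1})$, which is in $X_k$.
Every earlier point $(h,\theta)$ of this chain, including the first, has
$$
\theta\ge|h|+\gamma_{k+1}\ge|h|+|g_{k+1}|.
$$
Since $|g_{k+1}|$ is the new weight of $v_k$, these points are not in $X_k$.

Put $p_k=J^k(g_k,\theta_k)$.
By Lemma~\ref{lem-twist} we have shown that $p_k\notin X_k$, and that $p_{k+1}$ is the first point of $X_k$ on the forward orbit of $p_k$ if $k$ is even, and on the backward orbit if $k$ is odd.
By induction, the orbit segment between $p_0$ and $p_k$ misses $X_k$, so here we may replace the orbit of $p_k$ with that of $p_0$.

The points $p_k$ are distinct.
Thus the orbit of $p_0$ is infinite, and each finite part of it misses $X_k$ for large $k$.
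The points $(h,0)$ lie in all $X_k$, and $T(h,|h|)=(h^+,0)$, so $p_0$ is regular.

If the point $p_0'$ of a second itinerary is on the same orbit, then the segment between $p_0$ and $p_0'$ misses $X_k$ for large $k$, and so $p_{k+1}'=p_{k+1}$.
The remaining statements hold because all $p_k$ are on the orbit of $p_0$.
\end{proof}

\section{Graphs with prescribed sums over neighbours}\label{sec-real}

\subsection{Schemes and their realizations}

\begin{definition}
A {\it scheme} is a finite simple graph, whose vertices we call {\it nodes}, with a vector $m_i\in\OO^{d_i}$ for each node $i$ and a vector $x_{ij}\in\OO^{d_i}$ for each neighbour $j$ of $i$.
A {\it realization} is a finite graph $G$ with a graph homomorphism $v\mapsto i(v)$ onto the scheme and positive {\it labels} $a_v\in K$ such that
\begin{equation}\label{eq-real}
\sum_{w} a_w\,x_{i(v)i(w)}=a_v\,m_{i(v)}\qquad\hbox{for every vertex $v$}.
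\end{equation}
The sum is over the neighbours of $v$, counted with multiplicity.
\end{definition}

The {\it type} of a half-edge consists of the node and label of its vertex and those of the vertex it points to.
If we take several copies of a realization and rejoin the half-edges without changing their types, we again get a realization.

Below $\sigma$ runs over all embeddings $K\to\C$, and $\id$ is the inclusion $K\subset\R$.

\begin{proposition}\label{prop-real}
Consider a sequence of schemes with the same graph and the same $d_i$, indexed by a parameter $\lambda\to\infty$.
Assume the following.

{\noindent\rm(a)} Each $m_i$ is an $\OO$-linear combination of the vectors $x_{ij}$.

{\noindent\rm(b)} For each $\sigma$ there are masses $\pi_i^\sigma>0$ and a Hermitian matrix $H^\sigma$ supported on the edges,
with conjugate data for $\bar\sigma$, such that
$$
\sum_jH^\sigma_{ij}\,x_{ij}^\sigma=\pi_i^\sigma\,m_i^\sigma\qquad\hbox{for all $i$.}
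$$

{\noindent\rm(c)} The couplings $\kappa_{ij}^\sigma=H_{ij}^\sigma/\sqrt{\pi_i^\sigma\pi_j^\sigma}$ satisfy
$\kappa_{ij}^{\id}\ge\lambda^{1/4}(1+|\kappa_{ij}^\sigma|)$ for every edge and every $\sigma\ne\id$.

{\noindent\rm(d)} The vectors $m_i^\sigma$, $x_{ij}^\sigma$ and the numbers $(\pi_i^\sigma)^{\pm1}$ are bounded by a fixed power of $\lambda$.

\vspace{1mm}

Let $C$ be a sufficiently large constant and let $\LL=\lfloor\lambda^C\rfloor^{-1}\OO$.
For $a\in K$ considered at the node $i$ write $\hat a^\sigma=a^\sigma/\sqrt{\pi_i^\sigma}$.
Then for large $\lambda$ there is a realization with the following properties.

{\noindent$($i$)$} All labels lie in $\LL$ and satisfy $|\hat a^\sigma|\le3$.

{\noindent$($ii$)$} If $i$ and $j$ are adjacent, then for every label occurring over $j$, each vertex over $i$ has at least $\lambda^{1/5}$ half-edges pointing to vertices over $j$ with this label.

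{\noindent$($iii$)$} Let $i$ and $j$ be adjacent, and let $y\in\LL$, considered at $j$, satisfy
$$
\lambda^{1/4}\big(1+\max_{\sigma\ne\id}|\hat y^\sigma|\big)\le\hat y^{\id}\le\lambda^{-1/4}\kappa_{ij}^{\id}.
$$
Then each vertex over $i$ has a set of half-edges pointing to vertices over $j$ whose labels add up to $y$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop-real}}

Equip $K\otimes\R$ with the scalar product $\langle\xi,\eta\rangle=\sum_\sigma\xi^\sigma\bar{\eta^\sigma}$.
At a given node we measure $a$ by the norm of $\hat a$.
By~(d), non-zero elements of $\LL$ have norm at least $\lambda^{-O(1)}$.
If $C$ is large, the covering radius of $\LL$ is below any prescribed power of $\lambda^{-1}$.

\vspace{2mm}

{\noindent\it Step 1: the labels.}
Let $\mathcal B$ be the set where $1<\xi^{\id}<2$ and $|\xi^\sigma|<3$ for $\sigma\ne\id$.
There is a product measure with positive density on $\mathcal B$ for which the integral of $\xi\otimes\xi$ is the identity.
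So the identity is interior to the cone spanned by these tensors.
Fix finitely many points of $\mathcal B$ whose squares span all symmetric tensors and have the identity as a positive combination.

For a node $i$ approximate these points by points $\hat a$ with $a\in\LL$.
Call these $a$ the basic labels, and let $a_0$ be one of them.
Fix a small constant $r_0>0$.
For each $r=r_0,r_0/2,\ldots$ choose a maximal $r/2$-separated set of elements $f\in\LL$ of norm at most $r$, and add all $a_0+f$ to the labels.
We get a set $\mathcal A_i$ of $O(\log\lambda)$ labels with $\hat a\in\mathcal B$.
An element of $\LL$ of norm at most $r$ is a chosen $f$ plus an element of norm at most $r/2$. Consequently:
\begin{equation}\label{eq-net}
\begin{array}{c}
\hbox{each element of $\LL$ of norm $O(\log\lambda)$ is a sum}\\
\hbox{of $O(\log^2\lambda)$ differences of labels from $\mathcal A_i$.}
\end{array}
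\end{equation}
Set $\omega_i(a)=(\log\lambda)^{-2}$ for the non-basic labels.
Their total contribution is $o(1)$, so we can choose $\omega_i(a)$ for the basic labels between two positive constants to get
\begin{equation}\label{eq-mom}
\sum_{a\in\mathcal A_i}\omega_i(a)\langle\xi,\hat a\rangle\,\hat a=\xi\qquad\hbox{for all $\xi\in K\otimes\R$.}
\end{equation}

\vspace{2mm}

{\noindent\it Step 2: fractional neighbourhoods.}
For adjacent nodes $i,j$ and $a\in\mathcal A_i$, $b\in\mathcal A_j$ put
$$
N_{i,a}(j,b)=\omega_j(b)\sum_\sigma\kappa_{ij}^\sigma\,\hat a^\sigma\,\bar{\hat b^\sigma}.
$$
This number is real, and by~(c) it is at least $\kappa_{ij}^{\id}/(2\log^2\lambda)$.
Since $H^\sigma$ is Hermitian,
\begin{equation}\label{eq-bal}
\omega_i(a)N_{i,a}(j,b)=\omega_j(b)N_{j,b}(i,a).
\end{equation}
By~\eqref{eq-mom} we have $\sum_bN_{i,a}(j,b)\,b^\sigma=H_{ij}^\sigma a^\sigma/\pi_i^\sigma$.
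So by~(b) the vector $N_{i,a}$ lies in the affine space $\mathcal E$ of real solutions of
$$
\sum_{j,b}n(j,b)\,b\,x_{ij}=a\,m_i\qquad\hbox{in }(K\otimes\R)^{d_i}.
$$

\vspace{2mm}

{\noindent\it Step 3: rounding.}
We claim that every $n\in\mathcal E$ is within distance $\rho=O(\log^3\lambda)$ of an integer point of $\mathcal E$.
Round $n$ down to an integer vector $n_0$ and put $y_j=\sum_b(n-n_0)(j,b)\,b$.
Then $y_j$ has norm $O(\log\lambda)$.
By~(a) there are $y_j'\in\LL$ with $\sum y_jx_{ij}=\sum y_j'x_{ij}$.
By Cramer's rule and~(d), the kernel of the map $(y_j)\mapsto\sum y_jx_{ij}$ is spanned over $\R$ by vectors with entries in $\OO$ of size $\lambda^{O(1)}$.
Hence it is spanned by vectors with entries in $\LL$ of norm at most $1$, and we may take $y'$ within $O(1)$ of $y$.
Expanding each $y_j'$ by~\eqref{eq-net} and adding the result to $n_0$ proves the claim.

It follows that $N_{i,a}$ is a convex combination of integer points of $\mathcal E$ at distance at most $2\rho$ from it.
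Indeed, for a unit vector $e$ parallel to $\mathcal E$, an integer point $n$ within $\rho$ of $N_{i,a}+\rho e$ satisfies $(n-N_{i,a})\cdot e\ge0$.
So no hyperplane strictly separates $N_{i,a}$ from these points.
All their coordinates are at least $\kappa_{ij}^{\id}/(4\log^2\lambda)$.

\vspace{2mm}

{\noindent\it Step 4: gluing.}
Multiply the coefficients of these convex combinations by $\omega_i(a)$.
By~\eqref{eq-bal} we get positive numbers $\mu(i,a,n)$ with
$$
\sum_n\mu(i,a,n)\,n(j,b)=\sum_{n'}\mu(j,b,n')\,n'(i,a).
$$
This homogeneous system has integer coefficients, so it also has a solution in positive integers.
Take that many vertices over $i$ with label $a$, each with $n(j,b)$ half-edges of the corresponding types, and join the half-edges in pairs.
The resulting graph satisfies~\eqref{eq-real}, (i), and~(ii).

For~(iii), the identity~\eqref{eq-mom} gives $y=\sum_b\omega_j(b)\langle\hat y,\hat b\rangle\,b$.
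The coefficients lie between $\lambda^{1/4}/(2\log^2\lambda)$ and $O(\lambda^{-1/4}\kappa_{ij}^{\id})$.
Round them and correct the error by~\eqref{eq-net}.
They stay positive and smaller than the numbers of available half-edges.
\qed

\section{A renormalization with growing loops}\label{sec-scheme}

In this section and the next one $[K:\Q]\ge3$.

\subsection{The unit}

By Dirichlet's unit theorem there is a unit $\lambda_0>1$ with
$$
\lambda_0^{-3/5}<|\lambda_0^\sigma|<1\qquad\hbox{for all $\sigma\ne\id$}.
$$
Indeed, in logarithmic coordinates these inequalities define an open cone, which is non-empty since $1/([K:\Q]-1)<3/5$.
Every positive power of $\lambda_0$ exceeds its other conjugates and so generates $K$.
Hence $\arg\lambda_0^\sigma$ is an irrational multiple of $\pi$ for each non-real $\sigma$.

Let $\lambda\to\infty$ run through powers of $\lambda_0$, and put $\Lambda=\lambda^6$.
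By equidistribution we may assume that $|\sin\arg\Lambda^\sigma|$ is bounded away from zero for all non-real $\sigma$.
Fix large integers $N$, $n_1$, $n_2$, in this order, and set
$$
s=\Lambda^{n_1},\qquad t=s^{n_2},\qquad U=s^{20}=\Lambda^l,\qquad t^{12}=\Lambda^m.
$$
We write $A\lesssim A'$ if $|A|\le\lambda^{C_0}|A'|$ for large $\lambda$, with $C_0$ independent of $n_1$ and $n_2$.
We write $A\approx A'$ if both $A\lesssim A'$ and $A'\lesssim A$.
At the embedding $\id$ this notation also asserts that $A$ and $A'$ are positive.

\subsection{The scheme}

Put $B_n=\Lambda^{-n(n-1)/2}$.
Time is divided into {\it cycles}, and in the $n$-th cycle we write $B=B_n$ and $B'=B_{n+1}=\Lambda^{-n}B$.
A cycle consists of a {\it junction} followed by a {\it loop}.
At each moment each node has a {\it signal} in $K$.
The weight of a vertex will be its label times the signal of its node.
For a linear form $F=aB+bB'$ we write $F^\flat=a+b$.

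\vspace{2mm}

{\noindent\it Auxiliary nodes.}
These are twisted only in the junction.
Each of $P_1,P_2,P_3,S_1,S_2$ is twisted once, and its signal changes from $B$ to $B'$; for them we put $p_j=1$.
Each of $R^\varepsilon,Q^\varepsilon$, where $\varepsilon=\pm1$, is twisted twice, with signals
$$
p_jB\ \longrightarrow\ \eta_jB+(p_j-\eta_j-\varepsilon U)B'\ \longrightarrow\ p_jB'.
$$
Here $(p_j,\eta_j)=(s^{18},s^5)$ for $R^\pm$, and $(p_j,\eta_j)=(s^{15},s^2)$ for $Q^\pm$.

\vspace{2mm}

{\noindent\it Triangles.}
A triangle consists of three nodes, numbered $k=1,2,3$.
It is specified by a power $u$ of $\Lambda$, a form $Z=aB-bB'$, and numbers $I_k$.
Put $Z^-=u(aB-\Lambda bB')$.
The signal of the $k$-th node is $Z^--I_kB$ before the junction and $Z-I_kB'$ after it.

In the loop the triangle performs $n-\log_\Lambda u$ {\it periods}.
A period consists of twists of its nodes in the order $1,2,3,1,2,3$.
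Each twist divides the multiple of $Z$ in the signal of the twisted node by $\lambda^3$ and leaves the term $-I_kB'$ unchanged.
Since
$$
u\Lambda^{-n}(aB_n-bB_{n+1})=u(aB_{n+1}-\Lambda bB_{n+2}),
$$
the loop ends with the signals required at the start of the next cycle.

The {\it main triangle} $(y_1,y_2,y_3)$ has
$$
u=U,\qquad Z=2(B-\Lambda^{-2}B'),\qquad I_k=2U-x_k,\quad\hbox{where }x_k=2\Lambda^{-k}s^7.
$$
In the junction each $y_k$ is twisted twice in a row, and its signal passes from $x_kB-2U\Lambda^{-1}B'$ to $Z-I_kB'$.

There are also $N$ {\it driving triangles} $(y_1^e,y_2^e,y_3^e)$, where $1\le e\le N$.
With $[j]=(\Lambda^j-1)/(\Lambda-1)$ put
$$
u_e=\Lambda^{m+e},\qquad w_e=(u_e-1)[m+e+1]=(\Lambda u_e-1)[m+e],
$$
$$
X_e=[m+e+1]\,B-\Lambda u_e[m+e]\,B'.
$$
The $e$-th driving triangle has $u=u_e$, $Z=X_e+w_eB'$, and $I_k=w_e$.
Then $Z^--w_eB=X_e=Z-w_eB'$.
Its nodes keep the signal $X_e$ during the junction and are not twisted there.

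\vspace{2mm}

{\noindent\it Order of the junction.}
The twists are performed in the order
$$
P_1,\ P_2,\ P_3,\ R^\pm,\ Q^\pm,\ S_1,\ y_1,y_1,\ y_2,y_2,\ y_3,y_3,\ S_2,\ R^\pm,\ Q^\pm.
$$

\vspace{2mm}

{\noindent\it Edges.}
Call $R^\pm,Q^\pm,S_1,S_2$ the {\it inner} nodes. We join:
\begin{itemize}
\item any two nodes of the same triangle;
\item $P_1$ to every other auxiliary node, and $P_2$ to $P_3$;
\item every auxiliary node to every $y_k^e$, except $P_1$ to $y_1^e$;
\item every inner node to $y_1,y_2,y_3$;
\item each $R^\varepsilon$ to each $Q^{\varepsilon'}$, and $S_1$ to $R^\pm$ and $Q^\pm$.
\end{itemize}

\vspace{2mm}

{\noindent\it Vectors.}
The vector $m_i$ lists the decrease of the signal of $i$ at each of its twists.
The vector $x_{ij}$ lists the signal of $j$ at the same moments.
A twist in the junction contributes two coordinates, the coefficients of $B$ and $B'$.
The double twist of $y_k$ is listed once, with half of the total decrease.
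All the loop twists of a node together contribute two coordinates: the coefficient of its current multiple of $Z$, and the coefficient of $B'$.
In these two coordinates, for the $k$-th node of a triangle, the decrease is $(1-\lambda^{-3},0)$.
The signal of its $k'$-th node is $(1,-I_{k'})$ for $k'>k$ and $(\lambda^{-3},-I_{k'})$ for $k'<k$, and that of an auxiliary node is $(0,p_j)$.

\vspace{2mm}

In a realization, twisting a node means twisting all vertices over it.
Equation~\eqref{eq-real} says precisely that this changes the weights as prescribed by the signals.
Every signal in the junction has a positive coefficient at $B$, and signals decrease during the loop.
So all weights are positive for large $n$, and we obtain an infinite sequence of steps as in Section~\ref{sec-twist}.

\begin{proposition}\label{prop-scheme}
This scheme satisfies conditions {\rm(a)--(d)} of Proposition~\ref{prop-real}.
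Moreover, $R^+$ and $R^-$ have the same mass $\pi_R^\sigma$, and
\begin{equation}\label{eq-extra}
\kappa^{\id}_{y_1R^\pm}\approx s,\qquad |U^\sigma|^2\pi_R^\sigma\approx\max(1,|U^\sigma|)^2\,\pi_{y_k}^\sigma.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop-scheme}: condition (a)}

All $m_i$ are integral, since the signals of the main triangle are divisible by $2$.
We show that the $x_{ij}$ generate $\OO^{d_i}$.

The numbers $[j]$ and $[j+1]$ are coprime.
So $X_1$ and $X_2$ generate $\OO B+\OO B'$ together with either one of $B$ and $B'$.
The node $P_1$ sees the signal $B$ at $P_2$, and all other auxiliary nodes see $B'$ at $P_1$.
This settles the nodes that are twisted once.

For $R^\pm$ and $Q^\pm$ the vectors are pairs of forms $(F_1,F_2)$.
We already have all pairs with $F_1=F_2$, and $S_1$ gives $(B,B')$.
These generate all pairs with $F_1^\flat=F_2^\flat$.
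A neighbour among $R^\pm,Q^\pm$ gives a pair with $F_1^\flat-F_2^\flat=\pm U$, which is a unit.

For a node of a triangle, another node of the triangle gives a unit in the first loop coordinate, where all auxiliary nodes give zero.
For $y_k^e$ the node $P_2$ gives $(0,1)$.
For $y_k$ the remaining coordinates form a pair $(p,F)$.
The nodes $S_1$ and $S_2$ give $(1,B')$ and $(1,B)$, and $R^+$ gives a pair with $p-F^\flat=U$.

\subsection{Proof of Proposition~\ref{prop-scheme}: conditions (b)--(d)}

Fix $\sigma$, one from each conjugate pair.
In the equations below, elements of $K$ stand for their images under $\sigma$; we write $\lambda_\sigma$ and $\Lambda_\sigma$ for the images of $\lambda$ and $\Lambda$.
The letters $\lambda$, $s$, $t$ themselves always denote the large real numbers.

\vspace{2mm}

{\noindent\it Step 1: the sides of a triangle.}
Since $|\lambda_\sigma|\ne1$, there is a unique $\varkappa\in\C$ with
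$\varkappa\lambda_\sigma^2+\bar\varkappa\lambda_\sigma=\lambda_\sigma^3-1$.
We have $\varkappa\sim\lambda$ for $\sigma=\id$, and $|\varkappa|\le2\lambda^{3/5}$ otherwise.
Define a Hermitian matrix $L$ with zero diagonal, and numbers $M_k$, by
$$
L_{kk'}=\varkappa\,\bar{\lambda_\sigma}^{\,-k}\lambda_\sigma^{-k'}\quad\hbox{for }(k,k')=(1,2),(2,3),(3,1);\qquad M_k=|\lambda_\sigma|^{-2k}.
$$
Then
\begin{equation}\label{eq-L}
\sum_{k'>k}L_{kk'}+\lambda_\sigma^{-3}\sum_{k'<k}L_{kk'}=M_k(1-\lambda_\sigma^{-3}).
\end{equation}
On each triangle we take $(H,\pi)$ to be a positive multiple of $(L,M_k)$.
This solves the first loop equation, and gives~(c) for the sides.

Put $M=\sum M_k$ and $L^+=L_{12}+L_{13}+L_{23}$.
Summing~\eqref{eq-L} gives $L^++\lambda_\sigma^{-3}\bar{L^+}=M(1-\lambda_\sigma^{-3})$. Hence
\begin{equation}\label{eq-sign}
L^+\sim M\quad\hbox{for }\sigma=\id,\qquad L^+\sim-M\quad\hbox{otherwise.}
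\end{equation}

\vspace{2mm}

{\noindent\it Step 2: the nodes $y_k$, $R^\pm$, and $Q^\pm$.}
On the main triangle take $(L,M_k)$ itself, and give $R^\pm,Q^\pm$ a common mass $\pi_R$.
Put
$$
z_1=2U(1-\Lambda_\sigma^{-1}),\qquad z_2=2(1-\Lambda_\sigma^{-2}),\qquad z=z_1-z_2,
$$
$$
A_k=z_1\sum_{k'>k}L_{kk'}+z_2\sum_{k'<k}L_{kk'}-\frac{M_kz}2.
$$
Thus $z_1=(Z^-)^\flat$ and $z_2=Z^\flat$.
Apply $\flat$ to the junction equation of $y_k$ and subtract its second loop equation.
For $R^\varepsilon$ and $Q^{\varepsilon'}$ apply $\flat$ to the difference of the equations of the two twists.
All other nodes drop out, and we get
\begin{equation}\label{eq-flat}
\begin{aligned}
A_k&=U\sum_\varepsilon\varepsilon\,(H_{y_kR^\varepsilon}+H_{y_kQ^\varepsilon}),\\
2\pi_R\varepsilon U&=U\sum_{\varepsilon'}\varepsilon'H_{R^\varepsilon Q^{\varepsilon'}}+z\sum_kH_{R^\varepsilon y_k},\\
2\pi_R\varepsilon'U&=-U\sum_{\varepsilon}\varepsilon H_{Q^{\varepsilon'}R^\varepsilon}+z\sum_kH_{Q^{\varepsilon'}y_k}.
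\end{aligned}
\end{equation}
Let $g=s$ for $\sigma=\id$ and $g=0$ otherwise, and let $\Theta=z\sum\bar{A_k}/(4|U|^2)$.
Substitution shows that~\eqref{eq-flat} is solved by
$$
\pi_R=\frac{\re\Theta}2,\qquad H_{y_kR^\varepsilon}=H_{y_kQ^\varepsilon}=g+\frac{\varepsilon A_k}{4U},
$$
$$
H_{R^\varepsilon Q^{\varepsilon'}}=g^2+\frac{3gz}{2U}(\varepsilon-\varepsilon')-\frac{\sqrt{-1}}2\,\varepsilon\varepsilon'\im\Theta.
$$
We have $z\sim z_1$ for $\sigma=\id$ and $z\sim-z_2$ otherwise.
In both cases~\eqref{eq-sign} gives
$$
8|U|^2\pi_R=\re L^+\,\big(|z_1|^2-|z_2|^2\big)-\frac{M|z|^2}2\ \sim\ \frac{M|z|^2}2>0.
$$
For $\sigma=\id$ we get $\pi_R\approx1$. The couplings of $y_k$ with $R^\pm,Q^\pm$ are $\approx s$, and those of $R^\pm$ with $Q^\pm$ are $\approx s^2$.
For $\sigma\ne\id$ all these couplings are $\lesssim1$.
This gives~(c) for these edges, and also~\eqref{eq-extra}.

\vspace{2mm}

{\noindent\it Step 3: the nodes $S_1$ and $S_2$.}
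Define $H_{y_kS_2}$ and then $H_{y_kS_1}$ by the coefficient of $B$ in the junction equation of $y_k$ and by its second loop equation:
$$
\frac{M_k(x_k-2)}2=\sum_{k'>k}L_{kk'}x_{k'}+2\sum_{k'<k}L_{kk'}+\sum_{j=R^\pm,Q^\pm}H_{y_kj}\,\eta_j+H_{y_kS_2},
$$
$$
\sum_{k'}L_{kk'}I_{k'}=\sum_{j=R^\pm,Q^\pm}H_{y_kj}\,p_j+H_{y_kS_1}+H_{y_kS_2}.
$$
Now all equations of $y_k$ hold.
For $j=R^\pm,Q^\pm$ define $H_{jS_1}$ by the coefficient of $B$ in the difference of the two equations of $j$:
$$
\pi_R(p_j-2\eta_j)=H_{jS_1}+\sum_kH_{jy_k}(x_k-2)+
\begin{cases}
\sum_\varepsilon H_{jQ^\varepsilon}(p_Q-\eta_Q), & j=R^\pm,\\
\sum_\varepsilon H_{jR^\varepsilon}\,\eta_R, & j=Q^\pm.
\end{cases}
$$
The two equations of $j$ are now equivalent, whatever entries we choose for its remaining edges.

For $\sigma=\id$ the left sides dominate the terms already known, and
$$
H_{y_kS_2}\approx s^7,\qquad H_{y_kS_1}\approx s^{20},\qquad H_{R^\pm S_1}\approx s^{18},\qquad H_{Q^\pm S_1}\approx s^{15}.
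$$
Take $\pi_{S_1}=s^{28}$ and $\pi_{S_2}=s^8$.
The four couplings are then $\approx s^3,s^6,s^4,s$ respectively.

For $\sigma\ne\id$ put $\varrho=t^{-40}$.
Multiply by $\varrho^2$ all masses and entries chosen in Steps~2 and~3, including those of the main triangle, and take $\pi_{S_1}=\pi_{S_2}=\varrho$.
The earlier couplings and~\eqref{eq-extra} are unchanged.
The four new couplings are at most $\varrho^{1/2}s^{O(1)}\le1$.

For an inner node $j$ consider the equation of its last twist.
Let $\varphi_jB+\psi_jB'$ be the part of it that remains to be supplied by $P_1$ and the driving triangles.
For $\sigma\ne\id$ both coefficients are at most $\varrho s^{O(1)}$ in absolute value.
For $\sigma=\id$ they are at most $s^{O(1)}$, and $\varphi_j$ is positive, as the following table of coefficients of $B$ shows.
$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{|l|c|c|c|c|}
\hline
j & R^\pm & Q^\pm & S_1 & S_2\\
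\hline
\hbox{required, }\approx & s^5 & s^2 & s^{28} & s^8\\
\hline
\hbox{already supplied, }\lesssim & s^4 & s & s^{27} & s^7\\
\hline
\end{array}
$$

\vspace{2mm}

{\noindent\it Step 4: the proportions of the driving triangles.}
Dividing the signal of a node by a non-zero number only rescales its mass and its row and column of $H$.
It does not change the absolute values of the couplings, nor their signs if the number is positive.
So we divide the signals of the $e$-th driving triangle by $w_e$. Then it has $I_k=1$.

With positive numbers $r_e$ and $\pi_Y$ to be chosen, take $\pi_Yr_e(L,M_k)$ on this triangle.
For an auxiliary node $j$ take $H_{jy_k^e}=r_eW_{jk}$, and put $W_j=\sum_kW_{jk}$.
The driving triangles then supply $W_j(\alpha B-\beta B')$ to each equation of $j$, where
$$
\alpha=\sum_e\frac{r_e}{u_e-1},\qquad\beta=\sum_e\frac{r_e\Lambda_\sigma u_e}{\Lambda_\sigma u_e-1}.
$$
Put $\delta=\beta-\alpha$.

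For $\sigma=\id$ take $r_e=1$. Then $\alpha\approx t^{-12}$ and $\beta\sim\delta\sim N$.

For $\sigma\ne\id$ put $\nu=|\Lambda_\sigma|^m\ge t^{-7.2}$.
Note that $\nu$ is smaller than any prescribed power of $\lambda^{-1}$ if $n_1$ is large.
If $\sigma$ is real, take $r_e=1$.
If it is not, take
$$
r_e=|\Lambda_\sigma|^{-e}\big(1+\re(\omega\,\bar{u_e}/|u_e|)\big),\qquad\hbox{where }|\omega|=1/2.
$$
The sums of $u_e/|u_e|$ and of their squares are bounded independently of $N$, by our assumption on $\arg\Lambda_\sigma$.
Hence in the non-real case
\begin{equation}\label{eq-omega}
\sum_er_eu_e=\nu\big(N\omega/2+O(1)\big).
\end{equation}
We fix $N$ so large that the error is less than $N/8$.
Let $r=\sum r_e$. Up to errors $\lesssim\nu^2$ we have
\begin{equation}\label{eq-delta}
\beta=-\Lambda_\sigma\sum_er_eu_e,\qquad\delta=r+(1-\Lambda_\sigma)\sum_er_eu_e.
\end{equation}
So for every $\sigma\ne\id$, uniformly in $\omega$, we have $\beta\approx\nu$ and $-\alpha\sim\delta\sim r\approx1$.

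\vspace{2mm}

{\noindent\it Step 5: the remaining equations of the auxiliary nodes.}
For an inner node $j$ they are solved by
$$
W_j=\varphi_j/\alpha,\qquad H_{jP_1}=\psi_j+\beta W_j.
$$
Put $f=\sum_{j\ \rm inner}H_{P_1j}\,p_j$.
Denote the nodes $P_1,P_2,P_3$ by the indices $1,2,3$.
If the other auxiliary nodes supply $f_jB+h_jB'$ to $P_j$, then its equation is equivalent to
\begin{equation}\label{eq-P}
\delta W_j=f_j+h_j,\qquad\delta\pi_j=\beta f_j+\alpha h_j.
\end{equation}
The first relation defines $W_j$. In particular, $W_1=\pi_1/\beta$ and $W_3=\pi_3/\alpha$.
The second relations read
$$
\beta(H_{12}+H_{13}+f)=\delta\pi_1,\quad \beta H_{23}+\alpha\bar{H_{12}}=\delta\pi_2,\quad\alpha(\bar{H_{13}}+\bar{H_{23}})=\delta\pi_3.
$$
Elimination gives
$$
\beta H_{12}+\alpha\bar{H_{12}}=\delta(\pi_1+\pi_2)-\beta f-\beta\,\bar\delta\,\pi_3/\bar\alpha.
$$
As $|\alpha|\ne|\beta|$, there is a unique solution for any choice of masses.

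For $\sigma=\id$ take $(\pi_1,\pi_2,\pi_3)=(t^{18},t^{10},1)$.
For inner $j$ the numbers $W_j$ and $H_{jP_1}$ are positive and equal to $t^{12}s^{O(1)}$.
We find successively
$$
H_{12}=\pi_1(1+O(t^{-5})),\qquad H_{23}\approx t^{10},\qquad H_{13}\approx W_3\approx t^{12},
$$
and $W_2=W_1(1+O(t^{-5}))\approx t^{18}$.

For $\sigma\ne\id$ take $(\pi_1,\pi_2,\pi_3)=(\nu^2/s,\nu,1)$. Then
$$
H_{12},H_{13}\lesssim\nu,\qquad H_{23}\sim-1,\qquad W_1\approx\nu/s,\qquad W_2,W_3\lesssim1.
$$

\vspace{2mm}

{\noindent\it Step 6: the second loop equations of the driving triangles.}
They are the same for all $e$:
\begin{equation}\label{eq-drive}
\sum_j\bar{W_{jk}}\,p_j=\pi_Y\sum_{k'}L_{kk'}\qquad(k=1,2,3).
\end{equation}
Their sum is $\Sigma=2\pi_Y\re L^+$, where $\Sigma=\sum_j\bar{W_j}\,p_j$.
We use it to define $\pi_Y$, so we need $\Sigma$ to be real with the sign of $\re L^+$.

For $\sigma=\id$ we have $\Sigma=2W_1(1+O(t^{-5}))>0$.
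For $\sigma\ne\id$ the formulas of Step~5 give
$$
\bar\delta\,\Sigma=2\re(H_{12}+H_{13}+H_{23}+f)-\sum_{j\ \rm inner}p_j\,\bar{(\varphi_j+\psi_j)}.
$$
The right side tends to $-2$, and its imaginary part is at most $\varrho s^{O(1)}$ in absolute value.
If $\sigma$ is real, then $\Sigma<0$.
Otherwise, by~\eqref{eq-omega} and~\eqref{eq-delta}, the argument of $\delta$ takes values of both signs and of size $\approx\nu$ as $\omega$ goes around its circle.
These values dominate $\varrho s^{O(1)}$.
By continuity there is an $\omega$ for which $\Sigma$ is real and negative, and we fix it.
By~\eqref{eq-sign} we get $\pi_Y>0$ in all cases, and $\pi_Y\approx1$ for $\sigma\ne\id$.

It remains to split each $W_j$.
For $j\ne P_1,P_2$ put $W_{jk}=W_j/3$.
Put $W_{11}=0$ and
$$
W_{1k}=W_1(L_{1k}+L_{23}/2)/L^+\qquad(k=2,3).
$$
Define $W_{2k}$ by~\eqref{eq-drive}. These three numbers add up to $W_2$ by the choice of $\pi_Y$.
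For $\sigma=\id$ we have $\pi_YL^+=W_1(1+O(t^{-5}))$, and therefore
$$
W_{21}\sim\pi_Y(L_{12}+L_{13}),\qquad W_{22}\sim W_{23}\sim\pi_YL_{23}/2.
$$

\vspace{2mm}

{\noindent\it Step 7: the remaining couplings.}
For $\sigma=\id$ we have $L_{12}\sim\lambda^{-2}$, $L_{13}\sim\lambda^{-3}$, and $L_{23}\sim\lambda^{-4}$.
So $W_{1k}\sim\lambda^{2-k}W_1$ for $k=2,3$, while $\pi_1\sim NW_1$ and the mass of $y_k^e$ is $\sim\lambda^{2-2k}W_1$.
This gives the first entry of the following table.
The other entries are read off from Steps~5 and~6, using $\nu^{-1/2}\le t^{3.6}$.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{|l|c|c|}
\hline
\hbox{edges} & \kappa^{\id} & |\kappa^\sigma|,\ \sigma\ne\id\\
\hline
P_1\hbox{ to }y_2^e,\,y_3^e & \sim\lambda/\sqrt N & \lesssim s^{-1/2}\\
\hline
P_2\hbox{ to }P_1,\,y_k^e & \approx t^4 & \lesssim s^{1/2}t^{3.6}\\
\hline
P_2\hbox{ to }P_3 & \approx t^5 & \lesssim t^{3.6}\\
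\hline
P_3\hbox{ to }P_1,\,y_k^e & \approx t^3 & \lesssim s^{1/2}\\
\hline
\hbox{inner nodes to }P_1,\,y_k^e & \ge t^2 & \le1\\
\hline
\end{array}
$$
So~(c) holds for all edges.
All masses lie between fixed powers of $\lambda$, and all entries of $m_i$ and $x_{ij}$ are fixed Laurent polynomials in $\lambda$. This gives~(d).
\qed

\section{Simulation of a queue: proof of Theorem~\ref{thm-orbit}}\label{sec-sim}

\subsection{Queue machines}

A {\it queue machine} is a finite set $\mathcal Q$ of states with maps $\nx:\mathcal Q\times\{0,1\}\to\mathcal Q$ and $\out:\mathcal Q\to\{0,1\}^2$, where $\nx(q,0)\ne\nx(q,1)$.
A configuration is a state and a binary word.
One move removes the last letter $b$ and adds two letters at the front:
$$
(q,\,wb)\ \mapsto\ (\nx(q,b),\,\out(q)\,w).
$$
We require a state $q_*$ with $\out(q_*)=00$ and $\nx(q_*,0)=q_*$.
A configuration {\it dies} if it eventually becomes $(q_*,0\ldots0)$.

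\begin{lemma}\label{lem-queue}
There are a queue machine and a computable sequence of configurations $(q_0,w^{(i)})$ such that
the set of $i$ for which $(q_0,0^kw^{(i)})$ dies is independent of $k\ge0$ and undecidable.
\end{lemma}

\begin{proof}
It is standard that a universal Turing machine can be run on a queue over a finite alphabet: the tape is closed into a circle and rotated.
In each step a finite control removes one symbol and appends one or two symbols.
We may assume that there are always at least two symbols.

Encode the symbols by binary blocks of equal length whose first letter to be read is $1$, and allow any number of zeros between blocks.
Between blocks the queue machine writes zeros.
While reading a block it has room to write two blocks, and it writes the output due to the previous block, padded with zeros.
After the Turing machine halts, it passes to a final state and writes only zeros.
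Finally, let every state also record the last letter read.
\end{proof}

\subsection{The cyclic orders}

Fix such a machine and a numbering $\iota:\mathcal Q\to\{1,\ldots,|\mathcal Q|\}$.
Take a realization given by Propositions~\ref{prop-real} and~\ref{prop-scheme} with $\lambda$ large.
Fix a label $a_k$ occurring over $y_k$.
Our itineraries visit only vertices over $y_1,y_2,y_3$ with these labels, in cyclic order, once at each step that twists the main triangle.
A double twist counts as one step.

At such a vertex over $y_k$, call a half-edge {\it backward} if it points to a vertex over $y_{k-1}$ with label $a_{k-1}$,
and {\it forward} if it points to a vertex over $y_{k+1}$ with label $a_{k+1}$ (indices modulo $3$).
Let $(i,j)$ denote an arc that consists of $i$ backward and $j$ forward half-edges.
Let $(i,j)^c$ denote an arc that consists of all half-edges except $i$ backward and $j$ forward ones.
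Let $\Pi(i,j,b)$ denote a period with the six arcs
$$
(1+i,1+j),\quad(1,1),\quad(1,1),\quad(1+b,1+b)^c,\quad(1,1)^c,\quad(1,1)^c.
$$

Consider a run of the machine with configurations $(q_n,w_n)$, $n\ge n_0$, where $w_n$ has length $n-l-1\ge2$.
We assign to it the following itinerary, which starts with the loop of cycle $n_0$.
If $w_n=c_0c_1\ldots c_r$, then the $n-l$ periods of the $n$-th loop are
\begin{multline*}
\Pi(2,c_0,c_0),\ \Pi(c_0,c_1,c_1),\ \ldots,\ \Pi(c_{r-2},c_{r-1},c_{r-1}),\\
\Pi(c_{r-1},2+c_r,c_r),\ \Pi(c_r,0,0).
\end{multline*}
Let $b_n=c_r$. The three arcs of the next junction are
$$
(1,1)\cup E(q_n,b_n),\qquad(\iota(q_n),1),\qquad(1,1).
$$
Here $E(q,b)$ is a set of half-edges pointing to vertices over $R^+$ and $R^-$, with sums of labels to be specified below.

\begin{lemma}\label{lem-wire}
Suppose that each vertex over $y_1$ has sets of half-edges with the sums specified for $E(q,b)$.
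Then there is one realization with cyclic orders that contains the itineraries of all runs.
Two of them eventually coincide if and only if the runs do.
\end{lemma}

\begin{proof}
For each state $q$ take a vertex $V_q$ over $y_1$ with eight consecutive half-edges
$$
g_2,\ g_1,\ g_0,\ h_*,\ h_0,\ h_1,\ h_2,\ h_3,
$$
the first three backward and the others forward.
The arc from $g_i$ to $h_j$ is $(1+i,1+j)$.
Take also a vertex $V_q'$ over $y_2$ with consecutive backward half-edges $g'_{|\mathcal Q|},\ldots,g'_1$ followed by two forward ones, the second of which is its exit.
The arc from $g_i'$ to the exit is $(i,1)$.

Every other vertex that we use has one entrance and one exit, and we order its half-edges so that the arc between them is the prescribed one.
For $b=0,1$ join $h_b$ to $g_b$ by a chain of five such vertices, which completes a period with the letter $b$.
Join $h_{2+b}$ to the half-edge $g'_{\iota(q)}$ of $V'_{\nx(q,b)}$ by a chain of twelve vertices, which performs the rest of the last two periods and the first arc of the junction.
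No half-edge is used twice, since $\nx(q,0)\ne\nx(q,1)$.
Join the exit of $V_q'$ to the half-edge $g_2$ of $V_q$ through one vertex over $y_3$.

By Proposition~\ref{prop-real}(ii) there are enough backward and forward half-edges.
All these joins respect types.
So we can make them in a union of sufficiently many copies of the realization, and then pair the remaining half-edges according to their types.
The other cyclic orders are arbitrary.
The last statement holds because the walk in the $n$-th loop determines $(q_n,w_n)$.
\end{proof}

\subsection{The sum of the costs}

\begin{lemma}\label{lem-sum}
The sets $E(q,b)$ can be chosen so that for every run the sum of the costs lies in $K$ and is computable from $(n_0,q_{n_0},w_{n_0})$.
\end{lemma}

\begin{proof}
Consider the $j$-th period of a loop, counting from $j=0$.
A backward or forward half-edge has length equal to a constant multiple of $Z\Lambda^{-j}$ plus a constant multiple of $B'$.
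The total length of all half-edges at a vertex is a multiple of $Z\Lambda^{-j}$ alone.
So the terms with $B'$ cancel between $(1,1)$ and $(1,1)^c$, and $\Pi(0,0,0)$ costs $\mu_0Z\Lambda^{-j}$ for some $\mu_0\in\LL$.

A letter $c_j=1$ adds a forward half-edge to the first arc of the period.
It removes a forward and a backward half-edge from the fourth arc, and adds a backward half-edge to the first arc of the next period.
Again the terms with $B'$ cancel, and the extra cost is $\mu_1Z\Lambda^{-j}$, where
$$
\mu_1=(1-\lambda^{-3})(a_2-\lambda^{-3}a_3).
$$
Put $\val(c_0c_1\ldots)=\sum c_j\Lambda^{-j}$. By the rule of the machine,
$$
\val(w_{n+1})-\Lambda^{-2}\val(w_n)=\val(\out(q_n))-b_n\Lambda^{l-n}.
$$
Recall that $Z=2(B_n-\Lambda^{-2}B_{n+1})$ and $\Lambda^{l-n}B_{n+1}=U\Lambda B_{n+2}$.
Hence all the letters together cost
\begin{equation}\label{eq-letters}
2\mu_1\Big(\val(w_{n_0})B_{n_0}+\sum_{n\ge n_0}\big(\val(\out(q_n))B_{n+1}-U\Lambda\,b_nB_{n+2}\big)\Big).
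\end{equation}

The backward half-edges in the second arc of the $n$-th junction cost
$$
\iota(q_{n-1})(D_0B_n+D_1B_{n+1}),\qquad D_0=2a_1,\quad D_1=-a_1(2\Lambda^{-2}+I_1).
$$
We shall give $E(q,b)$ the sums of labels $\zeta\mp\Gamma(q,b)/(2U)$ over $R^\pm$, with $\zeta$ independent of $(q,b)$.
In the $n$-th junction it then costs
$$
2\zeta\big(\eta_RB_n+(p_R-\eta_R)B_{n+1}\big)+\Gamma(q_{n-1},b_{n-1})B_{n+1}.
$$
The other costs of cycle $n$ do not depend on the run.
They are the lengths of a bounded number of backward and forward half-edges, and the geometric sum
$$
\sum_{j<n-l}\mu_0Z\Lambda^{-j}=\frac{2\mu_0\big(B_n-\Lambda^{-2}B_{n+1}-UB_{n+1}+U\Lambda^{-1}B_{n+2}\big)}{1-\Lambda^{-1}}.
$$
So they have the form $C_0B_n+C_1B_{n+1}+C_2B_{n+2}$ with constant $C_i\in K$.
The coefficients of the geometric sum add up to $2\mu_0(1+\Lambda^{-1}-U)$, and hence $C_*=C_0+C_1+C_2$ lies in $2\LL$.

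With $q'=\nx(q,b)$ define
\begin{multline*}
\Gamma(q,b)=-2\zeta p_R-C_*-\iota(q')D_0-\iota(q)D_1\\
-2\mu_1\big(\val(\out(q'))-U\Lambda b\big).
\end{multline*}
Then the coefficient of $B_{n+1}$ in the total cost vanishes for every $n>n_0$.
All the series converge absolutely.
So the total cost is a computable combination of $B_{n_0}$ and $B_{n_0+1}$ with coefficients in $K$.

It remains to show that the sets $E(q,b)$ exist.
We consider all numbers at the nodes $R^\pm$.
Taking the constant $C$ of Proposition~\ref{prop-real} large, choose $\zeta\in\LL$ with
$$
|\hat\zeta^{\id}-s^{1/2}|\le1,\qquad|\hat\zeta^\sigma|\le s^{-3}\quad(\sigma\ne\id).
$$
Then $\Gamma/(2U)\in\LL$, and its term $\zeta p_R/U=\zeta/s^2$ has norm at most $1$.
The rest of $\Gamma$ has the form $\sum\xi_ka_k$ with $\xi_k^\sigma\lesssim\max(1,|U^\sigma|)$.
By Proposition~\ref{prop-real}(i) and~\eqref{eq-extra}, the norm of $\Gamma/(2U)$ is therefore $\lesssim1$.
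So $y=\zeta\mp\Gamma/(2U)$ has $\hat y^{\id}\sim s^{1/2}$ and $\hat y^\sigma\lesssim1$ for $\sigma\ne\id$.
Since $\kappa^{\id}_{y_1R^\pm}\approx s$, Proposition~\ref{prop-real}(iii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-orbit}]
Take the graph of Lemmas~\ref{lem-wire} and~\ref{lem-sum}.
Fix a large even $n_*$, and let $T$ be the interval exchange given by the weights at the beginning of the loop of cycle $n_*$.
It is defined over $K$.
Let $p$ be the point of the run that starts in this cycle from $(q_*,0\ldots0)$.

Given $i$, pad $w^{(i)}$ with zeros to length $n_0-l-1$ for an even $n_0\ge n_*$.
Let $p^{(i)}$ be the point of the run that starts from this word and the state $q_0$ in cycle $n_0$.
By Lemma~\ref{lem-sum} the points $p$ and $p^{(i)}$ lie in $K$, and $p^{(i)}$ is computable from $i$.

Each cycle contributes an odd number of terms to an itinerary.
So the itinerary of $p$ has an even number of terms before the loop of cycle $n_0$.
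By Lemmas~\ref{lem-itin} and~\ref{lem-wire}, the point $p^{(i)}$ is on the orbit of $p$ if and only if its configuration dies.
By Lemma~\ref{lem-queue} this is undecidable.

The point $p$ is regular and its orbit is infinite, so it lies in a minimal component.
We restrict $T$ to this component, using Remark~\ref{rem-comp}.
Membership in the component is decidable, so the orbit of $p$ remains undecidable.
\end{proof}

\section{Proofs of Theorems~\ref{thm-min} and~\ref{thm-bill}}\label{sec-proofs}

Let $T$ be a minimal interval exchange, let $p$ be a regular point, and let $q\ne p$.
Denote by $\chi:[0,1)\to\Z/2$ the indicator of the half-open interval between $p$ and $q$.
For each of the finitely many functions $\phi:[0,1)\to\Z/2$ that are constant on the exchanged intervals, consider the interval exchange
$$
T_\phi(x,i)=(Tx,\ i+\phi(x)+\chi(x))\qquad\hbox{of }[0,1)\times\Z/2.
$$

\begin{lemma}\label{lem-skew}
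The point $q$ is on the orbit of $p$ if and only if some $T_\phi$ is not minimal.
\end{lemma}

\begin{proof}
Let $q=T^np$. Then $q$ is regular too, so we may assume that $n>0$.
Let $g$ be a right-continuous step function with values in $\Z/2$ that jumps exactly at $Tp,\ldots,T^np$.
Inside the exchanged intervals $g\circ T+g$ jumps only at $p$ and $q$.
So $\phi=g\circ T+g+\chi$ is constant on each of them, and the graph of $g$ is invariant under $T_\phi$.

Conversely, let $T_\phi$ be non-minimal.
It has no periodic points, so it has a proper minimal component.
The number of points of this component over $x$ is a $T$-invariant step function, and hence equals $1$.
So the component is the graph of a step function $g$ with $g\circ T+g=\phi+\chi$.
On the orbit of the regular point $p$ the left side has an even number of jumps, and $\phi$ has none.
Since $\chi$ jumps at $p$, the point $q$ is on this orbit as well.
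\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-min}]
In degree at most two we have Boshernitzan's algorithm.
In higher degree, by Lemma~\ref{lem-skew}, an algorithm for minimality would decide the orbit of Theorem~\ref{thm-orbit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-bill}]
Let $[K:\Q]\ge3$, and take $T$ and $p$ from Theorem~\ref{thm-orbit}.
Replacing $T$ by $T^{-1}$ if necessary, we may assume that the forward orbit of $p$ is undecidable.
Let $\Delta_1,\Delta_2,\ldots$ be the exchanged intervals, and put $J_i=[2i,\,2i+|\Delta_i|]$.
Consider the closed squares
$$
\bar{\Delta_i}\times J_i,\qquad J_i\times J_i,\qquad J_i\times(-J_i),\qquad\bar{T\Delta_i}\times(-J_i).
$$
Cut each of them along a diagonal, and take respectively the upper left, upper right, lower right, and lower left half.
These triangles are pairwise disjoint. Remove them from a large rectangle with rational vertices.

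A ray going up from $(x,0)$, with $x$ interior to $\Delta_i$, is reflected by the four hypotenuses to the right, down, to the left, and up.
It meets no other triangle, and it returns to $[0,1)\times\{0\}$ at $(Tx,0)$.
So the vertical trajectory from $(p,0)$ meets this segment exactly in the forward orbit of $p$.
It meets no vertex, since $p$ is regular.

Now let $[K:\Q]\le2$, and fix a table and a vertical trajectory.
Consider the pairs $(x,v)$, where $x$ is a boundary point and $v$ is an inward unit vector parallel to an axis.
Parametrize them by $\det(x,v)$ on each side, for each $v$.
Apart from finitely many pairs, the billiard map on them is an interval exchange over $K$, and the trajectory gives a regular point $p\in K$.
Beyond its first segment, the trajectory passes through a given point of $K^2$ if and only if one of at most four computable pairs is on the forward orbit of $p$.
If $p$ is periodic, this is decidable.
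Otherwise we restrict the map to the minimal component of $p$.
Lemma~\ref{lem-skew} and Boshernitzan's algorithm decide whether a given $q$ equals $T^np$ for some $n\in\Z$.
If it does, we find $n$ by search and check its sign.
\end{proof}

\section{Open questions}\label{sec-open}

The number of intervals in our construction is very large, and we have not tried to estimate it.

\begin{problem}
Find the least number of intervals in Theorem~\ref{thm-orbit}.
Can the suspension surface have genus two or three?
\end{problem}

Our tables have obstacles, and their vertices are irrational.
With rational vertices and arbitrary angles a trajectory may take infinitely many directions, and the present method does not apply.

\begin{problem}
Does Theorem~\ref{thm-bill} hold for simply connected tables?
Is it decidable whether a rational ray in a polygon with rational vertices passes through a given rational point?
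\end{problem}

Boshernitzan~\cite{Bosh} also proved that minimal interval exchanges over quadratic fields are uniquely ergodic.

\begin{problem}
Is every minimal interval exchange over a cubic field uniquely ergodic?
\end{problem}

\end{document}
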